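\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\bx}{\mathbf x}
\newcommand{\te}{\theta}
\newcommand{\si}{\sigma}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\vp}{\varphi}
\newcommand{\Om}{\Omega}
\newcommand{\bO}{\overline\Omega}
\newcommand{\dO}{\partial\Omega}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\Id}{\mathrm{Id}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{hyp}[thm]{Hypothesis}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Rough PDEs with nonlinear boundary conditions]{Viscosity solutions of fully nonlinear rough PDEs with nonlinear boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
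We prove comparison, existence, uniqueness and continuity in the noise for fully nonlinear degenerate parabolic equations driven by a Brownian rough path, in any smooth bounded domain and under nonlinear oblique boundary conditions. The noise coefficients depend on the position and nonlinearly on the gradient, and need no compatibility with the boundary. We also construct the level-set flow by stochastic mean curvature with a prescribed contact angle. Brownian regularity is the threshold: for fractional Brownian motion, the well-posedness theorem holds if and only if the Hurst index is at least $1/2$.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the boundary value problem
\begin{equation}\label{main}
\begin{cases}
du=F(t,\te,u,Du,D^2u)\,dt+\sum_{l=1}^d\si^l(\te,Du)\,dx^l_t,& t>0,\ \te\in\Om,\\
B(\te,Du)=0,& t>0,\ \te\in\dO,\\
u_0(\te)=\alpha(\te),&\te\in\bO.
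\end{cases}
\end{equation}
Here $\Om\subset\R^n$ is a smooth bounded domain, $F$ is degenerate elliptic, $B$ increases in the direction of the outer normal $\nu$, and $x$ is a rough signal such as Brownian motion. Such problems describe interfaces which move with a random velocity and meet a wall at a given angle. They also arise in filtering and pathwise control of reflected diffusions.

For a $C^1$ driver, \eqref{main} is well posed in this generality \cite{Li,Is,Ba,IS}. For a rough driver the situation is the following.
\begin{itemize}
\item Without boundary, pathwise viscosity solutions were introduced by Lions and Souganidis \cite{LS98,LS00,So}. Rough transport noise is treated in \cite{CFO}, and Gubinelli, Tindel and Torrecilla \cite{GTT} formulated the theory through test functions controlled by the rough path. Nonlinear coefficients depending on $\te$ are studied in \cite{FGLS,Se,BKMZ}.
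\item With a boundary, the only well-posedness theory we know of for noise nonlinear in $Du$ is due to Gassiat and Seeger \cite{GS}. It requires a \emph{convex} domain, the \emph{homogeneous Neumann} condition, and coefficients $\si(Du)$ \emph{independent of $\te$}.
\item Gassiat \cite{Ga} showed that reflected rough differential equations may have many solutions. These equations are the characteristics of \eqref{main} in the linear first order case.
\end{itemize}
The proof of comparison in \cite{GS} has two steps.

\smallskip\noindent
\textit{(i)} Penalize $u_t(\te)-v_t(\eta)$ by a solution of the doubled equation
\begin{equation}\label{doubled}
d\Phi=\sum_{l=1}^d\big[\si^l(\te,D_\te\Phi)-\si^l(\eta,-D_\eta\Phi)\big]\,dx^l_t,
\end{equation}
which resembles $|\te-\eta|^2/\ep$ and cancels the noise. This idea is from \cite{LS98}.

\smallskip\noindent
\textit{(ii)} Arrange for $\Phi$ to satisfy strict boundary inequalities, and stop before the noise destroys them.

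\smallskip\noindent
The time available in (ii) shrinks with $\ep$. This is the reason given in \cite{GS} for the restrictions on the domain and the boundary condition, and \cite{Ga} indicates that the obstruction is real in general.

We show that Brownian motion is just regular enough to overcome it. Let $N_\rho(I)$ be the number of oscillations of size $\rho$ of the rough path on an interval $I$, and put $Q(I)=\limsup_{\rho\to0}\rho^2N_\rho(I)$. We assume that $Q$ is small on small intervals, which is almost surely true for Brownian motion. Our results are these.
\begin{itemize}
\item Problem \eqref{main} has a comparison principle and a unique solution, which depends continuously on the rough path (Theorem~\ref{thm:main}). All three restrictions above are removed, and the $\si^l$ need not commute.
\item The level-set flow by mean curvature, with space-dependent noise and a variable contact angle, is well defined in any smooth bounded domain (Theorem~\ref{thm:mcf}).
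\item Well-posedness fails almost surely for fractional Brownian motion with any Hurst index $H<1/2$. It also fails if $Q$ is only assumed finite (Theorem~\ref{thm:sharp}). This part is built on the example of \cite{Ga}.
\end{itemize}
Our coefficients $\si^l$ are smooth, of linear growth and independent of $u$. Thus we do not recover all of \cite{GS}, which allows arbitrary continuous paths and nonsmooth or quadratic $\si$. Dirichlet conditions are not considered.

Here is the idea of the proof. We take for $\Phi$ the action of a Hamiltonian $K_t(\te,p)$, convex in $p$, which plays the role of a metric. If $K_t$ is transported by the characteristic flow of the noise, then $\Phi$ solves \eqref{doubled}. The boundary inequalities require $\nu\cdot\partial_pK_t$ to have the sign of $B$. At distance $r$ from $\Sigma=\{\te\in\dO,\,B=0\}$, this sign survives an oscillation of the noise of size comparable to $r$. We therefore repair the metric at distance $2^{-j}$ from $\Sigma$ once per oscillation of size about $2^{-j}$. A rough transport equation along $\Sigma$ removes the first order cost of a repair, leaving a relative cost $4^{-j}$. Each dyadic scale then costs about $Q(I)$. Only $\log(1/\ep)$ scales are needed, so the total loss is a small power of $\ep$, which can be afforded.

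Several ingredients have precedents. A Riemannian energy adapted to the noise is used as a penalization in \cite{FGLS}. The exponential weight in Lemma~\ref{lem:ref} goes back to Lions and Sznitman \cite{LSz}, and penalizations adapted to $B$ to \cite{Is,Ba,IS}. Regularizing in time at a rate depending on the scale, at the price of a logarithmic loss, recalls the method of \cite{CDS} for hyperbolic equations.

Section~\ref{sec:flows} collects facts on rough flows, and Section~\ref{sec:visc} develops viscosity solutions. The metrics are constructed in Section~\ref{sec:metric} and the main theorem is proved in Section~\ref{sec:main}. Sections~\ref{sec:mcf} and~\ref{sec:sharp} treat mean curvature flow and the counterexamples.

\smallskip\noindent
\textbf{Notations:} the index $l$ is summed when repeated. We write $u_t=u(t,\cdot)$, $\delta x_{st}=x_t-x_s$ and $\jp p=(1+|p|^2)^{1/2}$. Subscripts $\te,p$ denote partial derivatives. The positive constants $c,C$ may change from line to line.

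\section{Rough flows and characteristics}\label{sec:flows}

\subsection{The driving noise}
Fix $\gamma\in(1/3,1/2)$. By a rough path $\bx$ we mean a limit of canonical lifts of smooth paths, in $1/\gamma$-variation on compact subintervals of $\R_+$; see \cite{FV}. Convergence of rough paths is meant in this sense. Let $\|\bx\|_I$ be the homogeneous $1/\gamma$-variation norm on a compact interval $I$. Let $N_\rho(I)$ be the least number of pieces in a partition of $I$ into intervals $I'$ with $\|\bx\|_{I'}\le\rho$; such counts appear in \cite{CLL}. Put
\[
Q(I)=\limsup_{\rho\to0}\rho^2N_\rho(I).
\]

\begin{hyp}\label{hyp:x}
For all $T,\beta>0$, the interval $[0,T]$ has a finite partition into intervals $I$ with $Q(I)\le\beta$.
\end{hyp}

\begin{lem}
Hypothesis~\ref{hyp:x} holds almost surely for the Stratonovich lift of Brownian motion. It holds for every path which is locally H\"older of exponent $\mu>1/2$.
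\end{lem}

\begin{proof}
In the second case Young's inequality gives $\|\bx\|_I\le C|I|^\mu$ locally, so $Q=0$.

For Brownian motion, let $\tau_0$ be the left end of $I$, and let $\tau_{i+1}$ be the first $t$ with $\|\bx\|_{[\tau_i,t]}=\rho$. By the strong Markov property and scaling, the variables $\rho^{-2}(\tau_{i+1}-\tau_i)$ are positive and i.i.d., with a law independent of $\rho$. Choose $c$ so that each exceeds $c$ with probability at least $1/2$, and put $k=\lceil4|I|/(c\rho^2)\rceil$. If $N_\rho(I)>k$, at most $k/4$ of the first $k$ variables exceed $c$. By Hoeffding's inequality this has probability at most $e^{-k/8}$. The Borel--Cantelli lemma along $\rho=2^{-j}$ and the monotonicity of $N_\rho$ give, almost surely, $Q(I)\le16|I|/c$ for all rational intervals $I$.
\end{proof}

\subsection{Flows and symbols}
For a smooth function $g(\te,p)$ on $\R^{2n}$, set
\[
|\nabla^kg|=\max_{|\mathsf a|+|\mathsf b|=k}\jp p^{|\mathsf b|}|\partial_\te^{\mathsf a}\partial_p^{\mathsf b}g|,
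\qquad
\|g\|_{m,k}=\max_{i\le k}\,\sup_{\R^{2n}}\jp p^{-m}|\nabla^ig|.
\]
We write $g\in S^m$ if $\|g\|_{m,k}<\infty$ for all $k$. A vector field on $\R^{2n}$ is \emph{admissible} if its $\te$-components are in $S^0$ and its $p$-components are in $S^1$.

\begin{prop}\label{prop:flow}
Let $V_1,\dots,V_d$ be admissible and $b_1,\dots,b_d\in S^0$. The equation $dz=V_l(z)\,dx^l$ generates a flow of smooth diffeomorphisms $\phi_{st}$, mapping the state at time $s$ to the state at time $t$, for all $s,t\ge0$. The flow and its derivatives depend continuously on $(s,t,\bx)$, locally uniformly in $z$. If $s\le t$ and $\rho=\|\bx\|_{[s,t]}$ is small enough, then for $g\in S^m$ and all $k$,
\begin{align*}
\|g\circ\phi_{ts}-g+(V_lg)\,\delta x^l_{st}\|_{m,k}&\le C_{m,k}\,\rho^2\|g\|_{m,k+2},\\
\Big\|\int_s^tb_l\circ\phi_{t\tau}\,dx^l_\tau-b_l\,\delta x^l_{st}\Big\|_{0,k}&\le C_k\,\rho^2.
\end{align*}
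\end{prop}

\begin{proof}
For coefficients in $C_b^\infty$ and the usual $C^k$ norms, these are the standard flow theorem and the first order Euler estimate \cite[Chapters 10 and 11]{FV}. The latter is applied to the equation and its variational equations, with the integral as an extra coordinate.

Near $(\te_0,p_0)$, use the coordinates $(\te-\te_0,(p-p_0)/\jp{p_0})$. On the ball of radius $1/2$, the fields $V_l$ and the functions $b_l$ and $\jp{p_0}^{-m}g$ have bounded derivatives, uniformly in $(\te_0,p_0)$. Cut them off outside the ball of radius $1/4$. For small $\rho$, trajectories from the ball of radius $1/8$ do not reach the cutoff. This gives the estimates, and concatenation gives the global flow.
\end{proof}

\subsection{Local solutions}
Let $\si^l\in S^1$. From now on $\phi_{st}$ is the flow of the admissible fields $V_l=-\si^l_p\cdot\partial_\te+\si^l_\te\cdot\partial_p$, and
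\[
R_{st}=\int_s^t(\si^l-p\cdot\si^l_p)\circ\phi_{s\tau}\,dx^l_\tau .
\]
For smooth $x$, Cartan's formula gives the identity of one-forms
\begin{equation}\label{exact}
\phi_{st}^*(p\cdot d\te)-p\cdot d\te=dR_{st}.
\end{equation}
It extends to rough paths by continuity. In particular $\phi_{st}$ is symplectic.

Let $\vp$ be smooth near a compact set, and put $(\Theta_t,P_t)(\te)=\phi_{st}(\te,D\vp(\te))$. While the norm of $\bx$ between $s$ and $t$ is small, in terms of the $C^2$ norm of $\vp$, the map $\Theta_t$ is a diffeomorphism near that set. The \emph{local solution issued from $\vp$ at time $s$} is defined by
\begin{equation}\label{char}
\Phi_t(\Theta_t(\te))=\vp(\te)+R_{st}(\te,D\vp(\te)).
\end{equation}
By \eqref{exact} we have $D\Phi_t(\Theta_t)=P_t$, so $\Phi$ is also the local solution issued from any $\Phi_t$ at time $t$. Its space derivatives are continuous in $(t,\te,\bx)$. For smooth $x$ it is a classical solution of $\partial_t\Phi=\si^l(\te,D\Phi)\dot x^l$.

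Local solutions of \eqref{doubled} are defined in the same way. Both $(\te,p)=(\te,D_\te\Phi)$ and $(\eta,q)=(\eta,-D_\eta\Phi)$ move by $\phi_{st}$, while $\Phi$ increases by $R_{st}(\te,p)-R_{st}(\eta,q)$. The next lemma applies to them as well.

\begin{lem}\label{lem:local}
\emph{(i)} If the datum depends smoothly on a parameter $\xi$, then $D_\xi\Phi$ is constant along characteristics.

\emph{(ii)} If $\vp\le\tilde\vp$ on a ball, then $\Phi_t\le\tilde\Phi_t$ on any smaller concentric ball for $t$ near $s$, uniformly for data bounded in $C^2$.

\emph{(iii)} In case \emph{(i)}, let $\xi_t(\te)$ be a continuous local branch of nondegenerate critical points of $\xi\mapsto\Phi_t(\te,\xi)$. Then $\Phi_t(\te,\xi_t(\te))$ is a local solution.
\end{lem}

\begin{proof}
Differentiate \eqref{char} in $\xi$. By \eqref{exact}, the term $P_t\cdot D_\xi\Theta_t$ appears on both sides, which gives (i). Applying (i) to $\vp+\xi(\tilde\vp-\vp)$, $0\le\xi\le1$, gives (ii). In (iii), the envelope has the same value and gradient at $(s,\te)$ as $\Phi(\cdot,\xi_s(\te))$. By (i), the parameter $\xi_s(\te)$ stays critical along the corresponding characteristic. Hence $\xi_t(\Theta_t)=\xi_s(\te)$, and the envelope satisfies \eqref{char}.
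\end{proof}

\section{Viscosity solutions to rough boundary value problems}\label{sec:visc}

\begin{hyp}\label{hyp:F}
The set $\Om$ is bounded and open with $C^\infty$ boundary. The functions $\si^l$ and $B$ are in $S^1$, and $\nu\cdot B_p\ge c>0$ on $\dO\times\R^n$. The function $F(t,\te,y,p,X)$ is continuous, nonincreasing in $y$ and nondecreasing in $X$. For each $M$ there is a modulus $\omega$ such that
\[
F(t,\te,y,p,X)-F(t,\eta,y,q,Y)\le\omega(\ep\la^2),\qquad\la=\jp p,
\]
whenever $t,|y|\le M$, $0<\ep\la^2\le1$, and
\begin{equation}\label{structure}
\begin{gathered}
|\te-\eta|\le M\ep\la,\qquad|p-q|\le M\ep\la^2,\\
X\xi\cdot\xi-Y\xi'\cdot\xi'\le M\ep^{-1}|\xi-\xi'|^2+M\ep\la^2(|\xi|^2+|\xi'|^2)\quad\text{for all }\xi,\xi'.
\end{gathered}
\end{equation}
\end{hyp}

\begin{rem}
The condition on $F$ is of the type used for smooth drivers in \cite{Ba}. It holds for Isaacs operators $\inf\sup\{\operatorname{tr}(AA^TX)+f\}$ if, uniformly in the controls, the coefficients $A(t,\te,p)$ and $f(t,\te,y,p)$ are continuous and locally bounded, $f$ is nonincreasing in $y$, and
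\[
|A|+|A_\te|+\jp p|A_p|+\jp p^{-1}|f_\te|+|f_p|\le C.
\]
To see this, test \eqref{structure} on the columns of $A(t,\te,p)$ and $A(t,\eta,q)$. One example is the stochastic mean curvature flow of graphs with a capillary condition:
\[
F=\operatorname{tr}X-\jp p^{-2}Xp\cdot p,\qquad\si^l=g_l(\te)\jp p,\qquad B=\nu\cdot p-\mathfrak c(\te)\jp p,\quad|\mathfrak c|<1.
\]
\end{rem}

\subsection{Definition and stability}
Our test functions are the sums $\Phi+g(t)$, with $\Phi$ a local solution and $g\in C^1$. They are local versions of the controlled test functions of \cite{GTT}, with drift $g'$. The resulting definition is that of \cite{LS98,GS}.

\begin{defn}\label{def:visc}
An upper semicontinuous $u:\R_+\times\bO\to\R$ is a subsolution if the following holds. Whenever $u-\Phi-g$ has a local maximum at $(t,\te)\in(0,\infty)\times\bO$, and either $\te\in\Om$ or $B(\te,D\Phi_t(\te))>0$, we have
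\[
g'(t)\le F(t,\te,u_t(\te),D\Phi_t(\te),D^2\Phi_t(\te)).
\]
Lower semicontinuous supersolutions are defined with minima and reversed inequalities. A viscosity solution of \eqref{main} is a sub- and supersolution with $u_0=\alpha$.
\end{defn}

For smooth $x$, we call \emph{classical} the semisolutions in the sense of \cite[Sections 7 and 8]{CIL}. They satisfy Definition~\ref{def:visc}.

\begin{prop}\label{prop:stab}
Let $\bx^k\to\bx$, and let $u^k$ be locally uniformly bounded subsolutions for $\bx^k$. Then
\[
\overline u_t(\te)=\limsup_{k\to\infty,\ (s,\eta)\to(t,\te)}u^k_s(\eta)
\]
is a subsolution for $\bx$. The same holds for supersolutions and the lower limit $\underline u$.
\end{prop}

\begin{proof}
Let $\overline u-\Phi-g$ have a local maximum at $(t_0,\te_0)$ as in the definition. Replace the datum $\Phi_{t_0}$ by $\Phi_{t_0}+|\te-\te_0|^4$, and $g$ by $g+(t-t_0)^2$. By Lemma~\ref{lem:local}(ii) the maximum becomes strict. Let $\Phi^k$ be the local solution for $\bx^k$ with the same datum. It converges to $\Phi$, with its space derivatives, on a fixed neighborhood. Along a subsequence, $u^k-\Phi^k-g$ has local maxima at points tending to $(t_0,\te_0)$, where the values of $u^k$ tend to $\overline u_{t_0}(\te_0)$. The strict boundary inequality persists, so we can pass to the limit.
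\end{proof}

\subsection{Doubling of variables}
We need a version of the theorem on sums. As in \cite{LS00}, we obtain it from sup-convolutions which follow the noise.

\begin{prop}\label{prop:sums}
Let $u$ be a subsolution, $v$ a supersolution, $\mu\in\R$, and $\Phi$ a local solution of \eqref{doubled}. Suppose that $u_t(\te)-v_t(\eta)-\Phi_t(\te,\eta)-\mu t$, restricted to $t\le t_0$, has a local maximum at $(t_0,\te_0,\eta_0)\in(0,\infty)\times\bO^2$. At this point put $p=D_\te\Phi$, $q=-D_\eta\Phi$ and $A_0=D^2\Phi$. Assume that
\begin{equation}\label{signs}
B(\te_0,p)>0\ \text{ if }\te_0\in\dO,\qquad B(\eta_0,q)<0\ \text{ if }\eta_0\in\dO.
\end{equation}
Then for each $\beta>0$ there are $X,Y$ with $\operatorname{diag}(X,-Y)\le A_0+\beta\,\Id$ and
\[
\mu\le F(t_0,\te_0,u_{t_0}(\te_0),p,X)-F(t_0,\eta_0,v_{t_0}(\eta_0),q,Y).
\]
\end{prop}

\begin{proof}
\emph{Step 1: decoupling.} Normalize $\Phi_{t_0}(\te_0,\eta_0)=0$ and put $A=A_0+\frac\beta2\Id$. Choose $\Lambda>0$ so large that $\Lambda|w-\zeta|^2+A\zeta\cdot\zeta-A_0w\cdot w$ is positive definite in $(w,\zeta)$. Let $S^+_t(\te,\xi)$ and $S^-_t(\eta,\xi')$ be the local solutions issued at time $t_0$ from
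\[
p\cdot(\te-\te_0)+\tfrac\Lambda2|\te-\te_0-\xi|^2
\quad\text{and}\quad
q\cdot(\eta-\eta_0)-\tfrac\Lambda2|\eta-\eta_0-\xi'|^2.
\]
Write $\zeta=(\xi,\xi')$. For $t=t_0$, Taylor's formula gives
\[
\Phi_t(\te,\eta)\le S^+_t(\te,\xi)-S^-_t(\eta,\xi')+\tfrac12A\zeta\cdot\zeta
\]
near $(\te_0,\eta_0,0)$, with equality only at that point. By Lemma~\ref{lem:local}(ii) the inequality persists for $t$ near $t_0$. Define
\[
U(t,\xi)=\max_\te\,[u_t(\te)-S^+_t(\te,\xi)],\qquad V(t,\xi')=\min_\eta\,[v_t(\eta)-S^-_t(\eta,\xi')],
\]
over small closed balls of $\bO$ centered at $\te_0$ and $\eta_0$. At $(t_0,0)$ the extrema are attained only at these centers. Moreover $U(t,\xi)-V(t,\xi')-\frac12A\zeta\cdot\zeta-\mu t-(t-t_0)^2$, restricted to $t\le t_0$, has a strict local maximum at $(t_0,0)$.

\emph{Step 2: the classical theorem on sums.} On a small closed neighborhood, maximize
\[
U(t,\xi)-V(s,\xi')-\tfrac12A\zeta\cdot\zeta-\mu t-(t-t_0)^2-j(t-s)^2-j(t-t_0)_+^3.
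\]
As $j\to\infty$ the maximizers tend to $t=s=t_0$, $\zeta=0$, and the values of $U,V$ there tend to $U(t_0,0),V(t_0,0)$. Apply \cite[Theorem 3.2]{CIL} with a parameter $\ep$ such that $\ep A^2\le\frac\beta2\Id$. The Hessian of the penalization has no entries coupling time and space, so the spatial blocks are bounded above by $A+\ep A^2$.

Approximating limiting jets by true ones, we get a second order superjet of $U$ at $(t_j,\xi_j)$ and a subjet of $V$ at $(s_j,\xi_j')$, with the same convergence of points and values. Their time slopes $\tau_j,\tau_j'$ and spatial blocks $X_j,Y_j$ satisfy
\begin{equation}\label{jets}
\tau_j-\tau_j'\ge\mu-o(1),\qquad\operatorname{diag}(X_j,-Y_j)\le A_0+(\beta+o(1))\Id.
\end{equation}

\emph{Step 3: back to the equation.} Let $\te_j$ realize $U(t_j,\xi_j)$. By Step 1, $\te_j\to\te_0$ and $u_{t_j}(\te_j)\to u_{t_0}(\te_0)$. The function $u_{t_j}(\te_j)-S^+_{t_j}(\te_j,\cdot)$ touches $U(t_j,\cdot)$ from below at $\xi_j$. Hence the spatial slope of the jet is $-D_\xi S^+$, and $X_j\ge-D^2_\xi S^+\to-\Lambda\Id$. Along a subsequence, $X_j\to X\ge-\Lambda\Id$, and similarly $Y_j\to Y$.

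Fix $X'>X$. For large $j$ we have $U(t,\xi)\le g_j(t)+P_j(\xi)$ near $(t_j,\xi_j)$, with equality there. Here $g_j$ and $P_j$ are quadratic, $g_j'(t_j)=\tau_j$ and $D^2P_j=X'$. The point $\xi_j$ is a nondegenerate critical point of $S^+_{t_j}(\te_j,\cdot)+P_j$. By Lemma~\ref{lem:local}(iii), the envelope $\Phi^j$ of $S^++P_j$ is a local solution, and $u-\Phi^j-g_j$ has a local maximum at $(t_j,\te_j)$. At this point $D\Phi^j\to p$ and
\[
D^2\Phi^j=S^+_{\te\te}-S^+_{\te\xi}(S^+_{\xi\xi}+X')^{-1}S^+_{\xi\te}\longrightarrow\Lambda\Id-\Lambda^2(\Lambda\Id+X')^{-1}\le X'.
\]
By \eqref{signs}, the subsolution inequality applies for large $j$. Letting $j\to\infty$ and then $X'\to X$ gives $\limsup\tau_j\le F(t_0,\te_0,u_{t_0}(\te_0),p,X)$. Symmetrically, $\liminf\tau_j'\ge F(t_0,\eta_0,v_{t_0}(\eta_0),q,Y)$. We conclude by \eqref{jets}.
\end{proof}

\section{Metrics adapted to the boundary condition}\label{sec:metric}

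In this section all constants depend only on $\Om$, $B$, $\si$ and $\gamma$.

\subsection{A reference metric}
Let $a$ be smooth on $\R^n$, negative in $\Om$, positive outside $\bO$, equal to the signed distance near $\dO$, and constant outside a compact set. Put
\[
r(\te,p)=\big(a(\te)^2+\jp p^{-2}B(\te,p)^2\big)^{1/2},\qquad\Sigma=\{r=0\}.
\]
Thus $r$ is the Euclidean norm of a pair of elements of $S^0$.

For $\te$ near $\dO$, let $\bar\te$ be the nearest boundary point, let $\nu=Da(\te)$, and write $p=p'+p_\nu\nu$ with $p'\perp\nu$. By obliqueness, there is a unique $h=h(\te,p')$ with $B(\bar\te,p'+h\nu)=0$. It satisfies
\[
|h|\le C\jp{p'},\qquad c|B(\bar\te,p)|\le|p_\nu-h|\le Cr\jp p.
\]
Implicit differentiation shows that $h$ obeys the estimates of $S^1$ on every region $\{|p_\nu|\le M\jp{p'}\}$. For small $r_0$, the set $\{r\le2r_0\}$ lies in such a region. On this set the map $\Pi(\te,p)=(\bar\te,p'+h\nu)$ is a retraction onto $\Sigma$, independent of $p_\nu$, and
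\begin{equation}\label{lip}
|f-f\circ\Pi|\le C\|f\|_{0,1}\,r\qquad\text{for }f\in S^0.
\end{equation}

Along a trajectory $\dot\te=K_p$, $\dot p=-K_\te$ of a Hamiltonian $K\in S^2$, the second derivative of $a(\te)$ is
\[
\mathcal A[K]=D^2a\,K_p\cdot K_p+Da\cdot(K_{p\te}K_p-K_{pp}K_\te).
\]

\begin{lem}\label{lem:ref}
There are $K^0\in S^2$ and $r_1>0$ such that $\nu\cdot K^0_p=0$ on $\Sigma$, and $K=K^0$ satisfies
\begin{equation}\label{metric}
\|K\|_{2,2}\le C,\quad K\ge c\jp p^2,\quad K_{pp}\ge c\,\Id,\quad\text{and}\quad\mathcal A[K]\ge c\jp p^2\ \text{ on }\{r\le r_1\}.
\end{equation}
\end{lem}

\begin{proof}
Take $\zeta\in C_c^\infty(\R)$ with $\zeta(s)=s$ on $[-1,1]$. For $\te$ near $\dO$ set
\[
\tilde K=p_\nu^2-2hM_1\jp{p'}\,\zeta\Big(\frac{p_\nu}{M_1\jp{p'}}\Big)+M_2\jp{p'}^2,
\]
which obeys the estimates of $S^2$. For large $M_1$ we have $\partial_{p_\nu}^2\tilde K\ge1$, and $\partial_{p_\nu}\tilde K=0$ at $p_\nu=h$. Next choose $M_2$ so large that $\tilde K_{pp}\ge c\,\Id$ and $\tilde K\ge\jp p^2$. Glue $\tilde K$ to $\jp p^2$ away from $\dO$ with a cutoff in $\te$, and put $K^0=e^{-\Lambda a}\tilde K$. On $\Sigma$ we have $a=0$ and $\nu\cdot\tilde K_p=0$, so
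\[
\mathcal A[K^0]=\mathcal A[\tilde K]+\Lambda\tilde K\,\tilde K_{pp}\nu\cdot\nu\ge\jp p^2
\]
for large $\Lambda$. Applying \eqref{lip} to $\jp p^{-2}\mathcal A[K^0]$ gives $r_1$.
\end{proof}

\subsection{Transport of the metric}
The next proposition is the core of the paper.

\begin{prop}\label{prop:metric}
There are $\kappa,Q_0>0$ with the following property. Let $I=[s_0,s_1]$ satisfy $\|\bx\|_I\le\kappa$ and $Q(I)\le Q_0$. For every large integer $J$ there are $K_t\in S^2$ and $\ep_t\in[2^{-J/2},2^{-J/4}]$, for $t\in I$, and times $s_0=\tau_0<\dots<\tau_N=s_1$, such that:

\emph{(i)} Each $K_t$ satisfies \eqref{metric}, with constants independent of $I,J,t$.

\emph{(ii)} On $\dO\times\R^n$ we have $\pm\nu\cdot\partial_pK_t\ge(cr-C2^{-J})\jp p$ wherever $\pm B\ge0$.

\emph{(iii)} On each of $[\tau_0,\tau_1],(\tau_1,\tau_2],\dots,(\tau_{N-1},\tau_N]$, the number $\ep_t$ is constant and $K_t=K_s\circ\phi_{ts}$. At the times $\tau_i$ the product $\ep_tK_t$ can only jump downwards.
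\end{prop}

\begin{proof}
The constants below do not depend on $\kappa$, provided it is small. Fix a smooth $\chi:\R_+\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

\emph{Step 1: a metric which follows the flow to first order on $\Sigma$.} For $f\in S^0$ put $Ef=\chi(r/r_0)\,f\circ\Pi$. The operator $E$ is bounded for each norm $\|\cdot\|_{0,k}$. The fields $W_l=\chi(r/r_0)\,D\Pi\,V_l$ are admissible, and
\begin{equation}\label{onSigma}
Ef=f,\qquad V_l(Ef)=W_lf,\qquad\nu\cdot\partial_p(Ef)=0\qquad\text{on }\Sigma.
\end{equation}
Let $\tilde\phi$ be the rough flow of the $W_l$, let $b_l=V_lK^0/K^0\in S^0$, and set
\[
f_t=-\int_{s_0}^tb_l\circ\tilde\phi_{t\tau}\,dx^l_\tau,\qquad G_t=K^0\exp(Ef_t).
\]
Proposition~\ref{prop:flow} gives $\|f_t\|_{0,k}\le C_k\kappa$. So $G_t$ is uniformly convex in $p$, and $\nu\cdot\partial_pG_t=0$ on $\Sigma$ by \eqref{onSigma}. On $\dO$ we have $|p_\nu-h|\ge cr\jp p$, and $p_\nu-h$ has the sign of $B$. Therefore
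\begin{equation}\label{signG}
\pm\jp p\,\nu\cdot\partial_p\log G_t\ge cr\qquad\text{where }\te\in\dO,\ \pm B\ge0.
\end{equation}

Let $s\le t$ and $\rho=\|\bx\|_{[s,t]}$. Since $f_t=f_s\circ\tilde\phi_{ts}-\int_s^tb_l\circ\tilde\phi_{t\tau}\,dx^l_\tau$, Proposition~\ref{prop:flow} gives $f_t-f_s=-(W_lf_s+b_l)\delta x^l_{st}+O(\rho^2)$ in every norm $\|\cdot\|_{0,k}$. Applying it also to $K^0\circ\phi_{ts}$ and $(Ef_s)\circ\phi_{ts}$, we get in the same norms
\[
e_{st}:=\log G_s\circ\phi_{ts}-\log G_t=\big[E(W_lf_s+b_l)-V_l(Ef_s)-b_l\big]\delta x^l_{st}+O(\rho^2).
\]
The bracket vanishes on $\Sigma$ by \eqref{onSigma}. With \eqref{lip}, this yields
\begin{equation}\label{defect}
\|e_{st}\|_{0,2}\le C\rho,\qquad|e_{st}|\le C\rho(\rho+r).
\end{equation}

\emph{Step 2: one clock for each distance to $\Sigma$.} For $0\le j\le J$, choose a partition $\mathcal P_j$ of $I$ into $N_{\kappa2^{-j}}(I)$ intervals on which $\|\bx\|\le\kappa2^{-j}$. Note that $\mathcal P_0=\{s_0,s_1\}$. Let the $\tau_i$ be the points of $\bigcup_j\mathcal P_j$. Given $t$, let $t_j$ be the last point of $\mathcal P_j$ strictly before $t$, with $t_j=s_0$ if $t=s_0$. Define
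\[
g_j=\log G_{t_j}\circ\phi_{tt_j},\qquad\chi_j=\chi(2^j\,r\circ\phi_{tt_j})\quad(j\ge1),
\]
\begin{equation}\label{defK}
\log K_t=g_0+\sum_{j=1}^J\chi_j\,(g_j-g_{j-1}).
\end{equation}
Between the times $\tau_i$, every function in this formula is transported by $\phi$, and hence so is $K_t$.

Apply Proposition~\ref{prop:flow} to $a$ and $B/\jp p$. It gives $|\nabla^k\chi_j|\le C2^{jk}$ for $k\le2$, and $|r\circ\phi_{tt_j}-r|\le C\kappa2^{-j}\le2^{-j-1}$. Thus $\chi_j=1$ on $\{r\le2^{-j-1}\}$ and $\chi_j=0$ on $\{r\ge3\cdot2^{-j}\}$. Put $\chi_0=1$, $\chi_{J+1}=0$ and $w_j=\chi_j-\chi_{j+1}$. Then
\[
\log(K_t/G_t)=\sum_{j=0}^Jw_j\,e_{t_jt}.
\]
On the support of $w_j$ we have $r\le C2^{-j}$, and also $r\ge2^{-j-2}$ if $j<J$. So these supports have bounded overlap. By \eqref{defect} and the Leibniz rule,
\[
|\nabla^k(w_je_{t_jt})|\le C\kappa2^{(k-2)j},\qquad k=0,1,2.
\]
Consequently
\[
\|\log(K_t/G_t)\|_{0,2}\le C\kappa,\qquad|\nabla^1\log(K_t/G_t)|\le C\kappa(r+2^{-J}).
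\]
Now fix $\kappa$ small. The first bound gives $\|K_t-K^0\|_{2,2}\le C\kappa$, hence (i). The second bound and \eqref{signG} give (ii).

\emph{Step 3: the cost of the jumps.} The term $g_0$ has no jumps. The $j$th term of the sum \eqref{defK} equals $\chi_j(e_{t_jt}-e_{t_{j-1}t})$. By \eqref{defect} it is bounded by $C\kappa4^{-j}$ at all times, and it jumps only on $\mathcal P_j\cup\mathcal P_{j-1}$. Thus the numbers $m_i=\sup|\log K_{\tau_i+}-\log K_{\tau_i}|$, $0<i<N$, satisfy
\[
\sum_im_i\le C\kappa\sum_{j=1}^J4^{-j}N_{\kappa2^{-j}}(I)\le C\kappa^{-1}Q(I)\,J+o(J).
\]
If $Q_0$ is small and $J$ is large, this is at most $\frac J4\log2$. The choice $\ep_t=2^{-J/4}\exp(-\sum_{\tau_i<t}m_i)$ completes the proof.
\end{proof}

\subsection{The action as a penalization}
Let $K$ satisfy \eqref{metric}, and let $L(\te,v)$ be its Legendre transform in $p$. Define
\[
\Phi^{\ep,K}(\te,\eta)=\inf\Big\{\int_0^\ep L(\te_s,\dot\te_s)\,ds:\ \te_0=\eta,\ \te_\ep=\te\Big\}.
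\]
Rescaling time shows that $\Phi^{\ep,K}$ depends only on the product $\ep K$, and is nonincreasing in it. Since $c|v|^2-C\le L\le C|v|^2$,
\begin{equation}\label{size}
c\,|\te-\eta|^2/\ep-C\ep\le\Phi^{\ep,K}(\te,\eta)\le C|\te-\eta|^2/\ep.
\end{equation}

\begin{lem}\label{lem:action}
There is $\ell_0>0$ such that, for $\ep<\ell_0$, the function $\Phi=\Phi^{\ep,K}$ is smooth on $\{|\te-\eta|<\ell_0\}$. On this set, put $p=D_\te\Phi$, $q=-D_\eta\Phi$ and $\la=\jp p$. Then:

\emph{(i)} A trajectory of $K$ joins $(\eta,q)$ to $(\te,p)$ in time $\ep$, and its momenta satisfy $c\la\le\jp{p_s}\le C\la$. Moreover
\[
|\te-\eta|\le C\ep\la,\qquad\ep\la\le C(|\te-\eta|+\ep),\qquad|p-q|\le C\ep\la^2.
\]

\emph{(ii)} $D^2\Phi\,(\xi,\xi')\cdot(\xi,\xi')\le C\ep^{-1}|\xi-\xi'|^2+C\ep\la^2(|\xi|^2+|\xi'|^2)$.

\emph{(iii)} If $K_t=K_s\circ\phi_{ts}$ satisfies \eqref{metric} for $t$ in an interval, then $\Phi^{\ep,K_t}$ is a local solution of \eqref{doubled} there.
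\end{lem}

\begin{proof}
By Tonelli's theory \cite[Chapter 6]{CS}, minimizers exist and are projections of trajectories $(\te_s,p_s)$ of $K$. Since $K$ is conserved, all $\jp{p_s}$ are comparable to $\la:=\jp{p_\ep}$. Thus $|\dot\te_s|\le C\la$ and $|\dot p_s|\le C\la^2$. Along the trajectory $L=p\cdot K_p-K\ge c\la^2-C$, so for a minimizer \eqref{size} gives $\ep\la\le C(|\te-\eta|+\ep)$.

Consider any trajectory with $\ell=\ep\la$ small. In the time $s/\ep$ and the variables $(\te,\ep p)$, the linearized equation has matrix
\[
\begin{pmatrix}\ep K_{p\te}&K_{pp}\\-\ep^2K_{\te\te}&-\ep K_{\te p}\end{pmatrix}
=\begin{pmatrix}0&K_{pp}\\0&0\end{pmatrix}+O(\ell).
\]
Hence $\ep^{-1}\partial\te_\ep/\partial p_0=\ep^{-1}\int_0^\ep K_{pp}\,ds+O(\ell)$, which has positive definite symmetric part. So $p_0\mapsto\te_\ep$ is strictly monotone, and a diffeomorphism onto its image, on the ball $\{\ep\jp{p_0}<\ell_*\}$ for some fixed $\ell_*$. For small $\ell_0$ every minimizer starts in this ball. It is therefore unique and smooth in its endpoints. The first variation formula gives $p=p_\ep$ and $q=p_0$, which proves (i).

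For (ii), compare with the paths $\te_s+(s/\ep)\xi+(1-s/\ep)\xi'$. Along the minimizer we have $|L_{vv}|\le C$, $|L_{v\te}|\le C\la$ and $|L_{\te\te}|\le C\la^2$, which gives the bound.

For (iii), the symplectic map $\phi_{st}$ sends trajectories of $K_s$ to trajectories of $K_t$. For $t$ near $s$, the image of a minimizer still starts in the ball above, so it is the minimizer between its endpoints. By \eqref{exact}, its action $\int(p\cdot\dot\te-K)$ has changed by $R_{st}(\te,p)-R_{st}(\eta,q)$. This is the definition of a local solution of \eqref{doubled}.
\end{proof}

\begin{lem}\label{lem:bdry}
There is $C_1$ with the following property. In Lemma~\ref{lem:action}, let $K$ be one of the metrics of Proposition~\ref{prop:metric}, let $\te,\eta\in\bO$, and suppose that $C_12^{-J}\le\ep\la\le1/C_1$. Then $B(\te,p)>0$ if $\te\in\dO$, and $B(\eta,q)<0$ if $\eta\in\dO$.
\end{lem}

\begin{proof}
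Suppose that $\te\in\dO$ and $B(\te,p)\le0$. Put $\ell=\ep\la$, and $a_s=a(\te_s)$ along the trajectory. We have $a_0\le0=a_\ep$ and $|\ddot a_s|\le C\la^2$, so $\dot a_\ep\ge-C\ell\la$. On the other hand, Proposition~\ref{prop:metric}(ii) gives
\begin{equation}\label{adot}
\dot a_\ep=\nu\cdot K_p(\te,p)\le(C2^{-J}-c\,r(\te,p))\la.
\end{equation}
Hence $r(\te,p)\le C\ell$. Since $r$ varies by at most $C\ell$ along the trajectory, the whole trajectory lies in $\{r\le r_1\}$ if $C_1$ is large. There $\ddot a_s\ge c\la^2$ by \eqref{metric}. Taylor's formula and $a_0\le a_\ep$ now give $\dot a_\ep\ge c\ell\la/2$. This contradicts \eqref{adot} for large $C_1$. The argument at $\eta$ is the same, with time reversed and the opposite sign of $B$.
\end{proof}

\section{Equation with nonlinear oblique condition}\label{sec:main}

We first record some barriers. Any $\alpha\in C(\bO)$ is a uniform limit of smooth functions $\vp$, constant outside a compact set, with $B(\te,D\vp)>0$ on $\dO$. Indeed, add $\beta\tanh(Ma)$ to a smooth approximation, with $\beta$ small and $\beta M$ large. Subtracting this term gives the opposite sign.

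\begin{lem}\label{lem:barrier}
Let $\vp$ be such a function and $T>0$. There are $\rho_1,C>0$, independent of $\bx$, with the following property. If $s\le t\le T$, $\|\bx\|_{[s,t]}\le\rho_1$, $M\ge0$, and $u$ is a subsolution with $u_s\le\vp+M$, then
\[
u_t\le\vp+M+C(\|\bx\|_{[s,t]}+t-s).
\]
The symmetric statement holds for supersolutions.
\end{lem}

\begin{proof}
For small $\rho_1$, the local solution $\Phi$ issued from $\vp$ at time $s$ exists near $\bO$ up to some time $t'\in(t,T+1)$. It satisfies $\|\Phi_\tau-\vp\|_{C^2}\le C\|\bx\|_{[s,\tau]}$, and $B(\te,D\Phi_\tau)>0$ on $\dO$. Take a positive $C>\sup F(\tau,\te,\Phi,D\Phi,D^2\Phi)$. For $\beta>0$, a positive maximum of $u_\tau-\Phi_\tau-M-C(\tau-s)-\beta/(t'-\tau)$ on $[s,t')\times\bO$ would contradict Definition~\ref{def:visc}. Let $\beta\to0$.
\end{proof}

\begin{thm}\label{thm:main}
Assume Hypotheses~\ref{hyp:x} and~\ref{hyp:F}. Then:

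\emph{(i)} If $u$ is a subsolution, $v$ is a supersolution and $u_0\le v_0$, then $u\le v$ on $\R_+\times\bO$.

\emph{(ii)} For every $\alpha\in C(\bO)$, problem \eqref{main} has a unique viscosity solution $u$.

\emph{(iii)} Let $\bx^k\to\bx$ be any rough paths, let $\alpha^k\to\alpha$ uniformly, and let $u^k$ be corresponding viscosity solutions. Then $u^k\to u$ locally uniformly on $\R_+\times\bO$.

In particular this holds for Stratonovich Brownian motion, outside a null set which does not depend on $\Om,F,\si,B$ or $\alpha$.
\end{thm}

\begin{proof}
(i) By induction over a partition, it is enough to consider an interval $I=[s_0,s_1]$ as in Proposition~\ref{prop:metric}, with $u_{s_0}\le v_{s_0}$. Suppose that $u\le v$ fails on $I$. Then for some $\mu>0$,
\[
m=\max_{I\times\bO}\,[u-v-\mu(t-s_0)]>0.
\]
For large $J$ put $\Phi_t=\Phi^{\ep_t,K_t}$, restricted to $\te,\eta\in\bO$ with $|\te-\eta|\le\ell_0/2$. By Proposition~\ref{prop:metric}(iii) and Lemma~\ref{lem:action}(iii), $\Phi$ is a local solution of \eqref{doubled} on each $(\tau_i,\tau_{i+1}]$, and it only jumps upwards. So it is lower semicontinuous, and
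\[
u_t(\te)-v_t(\eta)-\mu(t-s_0)-\Phi_t(\te,\eta)
\]
attains its maximum at some $(t,\te,\eta)$, depending on $J$. Write $\ep=\ep_t$. By \eqref{size}, $\Phi\le0$ on the diagonal, and hence
\begin{equation}\label{pen}
u_t(\te)-v_t(\eta)-\mu(t-s_0)\ge m+c\,|\te-\eta|^2/\ep-C\ep.
\end{equation}

Let $J\to\infty$. Then $\ep\to0$, and $|\te-\eta|\to0$ by \eqref{pen}. By semicontinuity, the upper limit of the left side of \eqref{pen} is at most $m$. Thus $|\te-\eta|^2/\ep\to0$, and $\ep\la^2\to0$ by Lemma~\ref{lem:action}(i). For large $J$, \eqref{pen} also shows that $t>s_0$ and $u_t(\te)>v_t(\eta)$. In particular these two values stay bounded.

We have $2^{-J/2}\le\ep\la\to0$, so Lemma~\ref{lem:bdry} gives \eqref{signs}. Apply Proposition~\ref{prop:sums} with $\beta=\ep\la^2$. By Lemma~\ref{lem:action}, the conditions \eqref{structure} hold with $M$ independent of $J$. Since $F$ is nonincreasing in $y$, we obtain $\mu\le\omega(\ep\la^2)\to0$, a contradiction.

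(iii) On $[0,T]$ we have $\sup_k\|\bx^k\|_{[s,t]}\to0$ as $t-s\to0$. Iterating Lemma~\ref{lem:barrier} a fixed number of times, with a fixed $\vp$, bounds the $u^k$ uniformly on $[0,T]\times\bO$. The same lemma, with $s=0$ and $\vp$ close to $\alpha$, gives $\overline u_0=\underline u_0=\alpha$. Proposition~\ref{prop:stab} and (i) give $\overline u\le\underline u$. Hence $u^k$ converges locally uniformly to a viscosity solution, which is unique by (i).

(ii) The proof of (iii) did not assume existence for $\bx$, so it suffices to treat smooth $x$. Let $u$ be the supremum of all classical subsolutions which are at most $\alpha$ at time $0$. This family contains $\vp-g(t)$ whenever $\vp\le\alpha$ is smooth, $B(\te,D\vp)<0$ on $\dO$, $g(0)=0$ and $g'$ is large enough. Together with Lemma~\ref{lem:barrier}, this shows that $u$ is locally bounded and that both its semicontinuous envelopes equal $\alpha$ at time $0$. By Perron's method \cite[Sections 4 and 7]{CIL}, the upper envelope is a classical subsolution and the lower one is a classical supersolution. They coincide by (i).
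\end{proof}

\begin{rem}\label{rem:local}
The proof only uses partitions with $Q(I)\le Q_0$, where $Q_0$ does not depend on $F$. It is local in time, so the theorem holds on $[0,T)$ if Hypothesis~\ref{hyp:x} holds on compact subintervals of $[0,T)$. For smooth drivers the solution is the classical one, so (iii) contains the Wong--Zakai theorem for \eqref{main}.
\end{rem}

\section{Mean curvature flow with a contact angle}\label{sec:mcf}

Let $n\ge2$, let $\Om$ be as before, and put $\mathsf P_p=\Id-p\otimes p/|p|^2$. Consider
\begin{equation}\label{mcf}
du=\operatorname{tr}(\mathsf P_{Du}D^2u)\,dt+\si^l(\te,Du)\,dx^l\ \text{ in }\Om,\qquad\nu\cdot Du=\mathfrak c(\te)|Du|\ \text{ on }\dO.
\end{equation}
Here $\mathfrak c$ is smooth with $|\mathfrak c|<1$. The $\si^l$ are positively homogeneous of degree one in $p$ and smooth for $p\ne0$, with derivatives bounded on $\{|p|=1\}$. For $\si^l=g_l(\te)|p|$, the level sets move by mean curvature plus the noise $g_l(\te)\dot x^l$, and $\mathfrak c$ is the cosine of their contact angle.

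For smooth $x$ the following is known \cite{Ba,IS}. Classical semisolutions of \eqref{mcf} satisfy comparison, and there is a unique solution for each $\alpha\in C(\bO)$. Continuous nondecreasing functions of a solution $u$ are solutions. By passage to the limit, $\mathbf 1_{\{u\ge y\}}$ is then a subsolution and $-\mathbf 1_{\{u\le y\}}$ is a supersolution.

\begin{thm}\label{thm:mcf}
Let $\bx$ satisfy Hypothesis~\ref{hyp:x} and let $\alpha\in C(\bO)$. Let $x^k$ be smooth paths whose lifts converge to $\bx$. Then the solutions $u^k$ of \eqref{mcf} with datum $\alpha$ converge locally uniformly on $\R_+\times\bO$, to a limit $u$ independent of the sequence. The sets $\{u_t>0\}$ and $\{u_t<0\}$ depend on $\alpha$ only through $\{\alpha>0\}$ and $\{\alpha<0\}$, respectively.
\end{thm}

\begin{proof}
\emph{Step 1: homogeneous metrics.} In Sections~\ref{sec:flows} and~\ref{sec:metric}, restrict to $p\ne0$, replace $\jp\cdot$ by $|\cdot|$, and let $S^m$ consist of symbols homogeneous of degree $m$. Take $B=Da\cdot p-\mathfrak c|p|$. Proposition~\ref{prop:flow}, Lemma~\ref{lem:ref} and Proposition~\ref{prop:metric} hold with the same proofs, since every construction there preserves homogeneity.

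Now $L$ is the square of a Finsler norm, and \eqref{size} holds without the term $C\ep$. Minimizers with $\te\ne\eta$ are geodesics of constant nonzero speed. The endpoint map in the proof of Lemma~\ref{lem:action} extends continuously to $p_0=0$ and remains strictly monotone. So Lemmas~\ref{lem:action} and~\ref{lem:bdry} hold off the diagonal, with $\la=|p|$ comparable to $|\te-\eta|/\ep$.

In Definition~\ref{def:visc} we allow only test functions with nonzero gradient. The proof of Proposition~\ref{prop:stab} is unchanged. So is that of Proposition~\ref{prop:sums} when $p,q\ne0$, since it only uses gradients near $p$ and $q$.

The $u^k$ are bounded by $\max|\alpha|$. Fix $y>y'$. Let $\mathcal E$ and $\mathcal E'$ be the sets of cluster points in $\R_+\times\bO$ of the sets $\{u^k\ge y\}$ and $\{u^k\le y'\}$, and let $\mathcal E_t,\mathcal E_t'$ be their time slices. By stability, $\mathbf 1_{\mathcal E}$ is a subsolution and $-\mathbf 1_{\mathcal E'}$ is a supersolution. We shall prove that $\mathcal E\cap\mathcal E'=\emptyset$.

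\emph{Step 2: no nucleation.} Fix $T$, a point $\te_0\in\bO$ and a closed ball $\mathcal B$ centered at $\te_0$. Choose $\vp$ as in Section~\ref{sec:main}, with $\vp(\te_0)<0$ and $\vp>1$ on $\bO\setminus\mathcal B$. By Sard's theorem, $(0,1)$ contains a nontrivial compact interval of regular values of $\vp$. Let $\zeta$ be smooth and nondecreasing, rising from $0$ to $1$ in the interior of this interval.

By homogeneity $R_{st}=0$, so the local solution $\Phi^k$ issued from $\vp$ at time $s\le T$ just moves these regular level sets. Hence $\zeta(\Phi^k_t)$, extended by $0$ and $1$, is smooth for $s\le t\le s+\tau$ and satisfies $B\ge0$ on $\dO$. The number $\tau>0$ and the $C^2$ bounds are independent of $k$ and $s$. Thus $\zeta(\Phi^k_t)+C(t-s)$ is a classical supersolution. Reduce $\tau$ and compare with $\mathbf 1_{\{u^k\ge y\}}$. We find that if $u^k_s<y$ on $\mathcal B\cap\bO$, then $u^k_t<y$ on a fixed neighborhood of $\te_0$ for $s\le t\le s+\tau$.

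It follows that $\mathcal E_0\subset\{\alpha\ge y\}$. It also follows that $\operatorname{dist}(\te_0,\mathcal E_s)\to0$ as $s\uparrow t$, whenever $t>0$ and $\te_0\in\mathcal E_t$. The symmetric statements hold for $\mathcal E'$. In particular $\mathcal E_0\cap\mathcal E_0'=\emptyset$.

\emph{Step 3: avoidance.} Let $I=[s_0,s_1]$ be as in Proposition~\ref{prop:metric}. Suppose that $\mathcal E$ and $\mathcal E'$ are disjoint at time $s_0$ but meet during $I$. Put $\Phi_t=\Phi^{\ep_t,K_t}$ and
\[
m(t)=3\wedge\inf\{\Phi_t(\te,\eta):\te\in\mathcal E_t,\ \eta\in\mathcal E_t'\}.
\]
For large $J$ we have $m(s_0)=3$. The function $m$ is lower semicontinuous, and left continuous by Step 2. Let $t_0>s_0$ be the first time at which $m(t)\le2-(t-s_0)/|I|$. Equality holds at $t_0$, so $m(t_0)\in[1,2]$.

Let $(\te_0,\eta_0)$ realize $m(t_0)$. Then $\mathbf 1_{\mathcal E}(t,\te)+\mathbf 1_{\mathcal E'}(t,\eta)-\Phi_t(\te,\eta)-t/|I|$, restricted to $t\le t_0$, has a local maximum at $(t_0,\te_0,\eta_0)$. There $c\le\ep\la^2\le C$, so $\ep\la$ is comparable to $\sqrt\ep$, and Lemma~\ref{lem:bdry} applies for large $J$. Use Proposition~\ref{prop:sums} with $\beta=1$, and test the matrix inequality on the columns of $\mathsf P_p$ and $\mathsf P_q$. Since $|\mathsf P_p-\mathsf P_q|\le C\ep\la$, we get
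\[
1/|I|\le\operatorname{tr}(\mathsf P_pX)-\operatorname{tr}(\mathsf P_qY)\le C_2,
\]
with $C_2$ independent of $I$ and $J$. This is impossible if $|I|<1/C_2$. Induction over a fine partition gives $\mathcal E\cap\mathcal E'=\emptyset$.

As $y>y'$ were arbitrary, $\overline u=\underline u$, which proves convergence. Interlacing two sequences shows that the limit does not depend on the sequence. Finally, if $\{\alpha>0\}\subset\{\tilde\alpha>0\}$, then $\alpha\le\zeta(\tilde\alpha)$ for a continuous nondecreasing $\zeta$ vanishing on $(-\infty,0]$. The inequality $u^k\le\zeta(\tilde u^k)$ passes to the limit and gives $\{u_t>0\}\subset\{\tilde u_t>0\}$. The negative sets are handled symmetrically.
\end{proof}

\section{Transport type equation: the threshold is sharp}\label{sec:sharp}

Let $\Om\subset\R^2$ be a smooth bounded domain which coincides with $\{\te_1>0\}$ in the ball of radius $10$ about the origin. It may be taken convex. For a scalar path $x$, consider
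\begin{equation}\label{example}
du=-\partial_1u\,dt+(\te_2\,\partial_1u+\te_1\,\partial_2u)\,dx,\qquad\nu\cdot Du=0\ \text{ on }\dO,\qquad\alpha(\te)=\te_2.
\end{equation}
After a cutoff away from $\bO$, Hypothesis~\ref{hyp:F} holds. The characteristics of \eqref{example} form the reflected equation of Gassiat \cite{Ga}, who proved that it has many solutions for fractional Brownian motion with $H<1/2$. We use his hyperbolic coordinates to draw the consequences for the PDE.

Call $x$ \emph{unstable at time $T$} if the following holds for all smooth $x^k\to x$ uniformly on $[0,T]$: the classical solutions $u^k$ do not converge pointwise on $[0,T)\times\bO$ to any element of $C([0,T]\times\bO)$.

\begin{lem}\label{lem:unstable}
Let $T\le1$, let $x$ be continuous with oscillation less than $1$ on $[0,T]$, and put $w_s=x_T-x_{T-s}$. Suppose that for $j\ge j_0\ge1$ there are times $T\ge s_j\downarrow0$ and lags $0<\Delta_j<s_j-s_{j+1}$ with
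\begin{equation}\label{crit}
\int_{s_{j+1}+\Delta_j}^{s_j}\big(w_s-w_{s-\Delta_j}-2\cdot4^{j+1}\Delta_j\big)_+\,ds>4^{-j}.
\end{equation}
Then $x$ is unstable at time $T$.
\end{lem}

\begin{proof}
Put $w^k_s=x^k_T-x^k_{T-s}$. By the representation formula for the Neumann problem \cite{Li}, $u^k_{T-s}(\te)=Z_2(T)$, where $Z$ is the normally reflected characteristic with $Z(s)=\te$. Inside the ball of radius $10$ it solves
\[
dZ_1=Z_2\,dw^k-ds+d\mathsf L,\qquad dZ_2=Z_1\,dw^k,\qquad Z_1\ge0,
\]
where $\mathsf L$ is nondecreasing and grows only when $Z_1=0$. The origin is stationary, so $u^k_t(0)=0$.

Start instead from $(0,4^{-i})$ at time $s_i$, and write $Z=(R\sinh\vartheta,R\cosh\vartheta)$. Then
\[
dR=\sinh\vartheta\,ds,\qquad d\vartheta=dw^k-R^{-1}\cosh\vartheta\,ds+R^{-1}d\mathsf L.
\]
Thus $R$ is nondecreasing. Integrating from the last zero of $\vartheta$ shows that $0\le\vartheta\le1$ for large $k$. Hence $\cosh\vartheta\le2$ and $|Z|<10$ up to time $T$.

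If $R(s_{j+1})\ge4^{-j-1}$, then $\vartheta_s$ dominates the integrand of \eqref{crit}, with $w^k$ in place of $w$. For large $k$ this gives $R(s_j)\ge4^{-j}$. By finite induction,
\[
\liminf_{k\to\infty}u^k_{T-s_i}(0,4^{-i})\ge4^{-j_0}\qquad\text{for every }i\ge j_0.
\]
So no limit can be continuous at $(T,0)$.
\end{proof}

\begin{thm}\label{thm:sharp}
\emph{(i)} Let $x$ be a fractional Brownian motion with Hurst index $H<1/2$. Almost surely, $x$ is unstable at every sufficiently small rational time $T>0$. If $\gamma<H$, the comparison principle for \eqref{example} fails almost surely.

\emph{(ii)} There is a rough path with $Q(I)<\infty$ for every compact interval $I$, for which \eqref{example} has no viscosity solution.
\end{thm}

\begin{proof}
(i) Fix a rational $T$; then $w$ is again a fractional Brownian motion. Take $s_j=1/j$, and define $\Delta_j$ by $2\cdot4^{j+1}\Delta_j=\Delta_j^H$. The integral in \eqref{crit} equals $\Delta_j^H\int(Y_s-1)_+\,ds$, where $Y_s=\Delta_j^{-H}(w_s-w_{s-\Delta_j})$ is standard Gaussian. The correlation of $Y_s$ and $Y_{s'}$ is $\varrho((s-s')/\Delta_j)$, for a fixed $\varrho\in L^1(\R)$. By the Hermite expansion, the covariance of $(Y_s-1)_+$ and $(Y_{s'}-1)_+$ is at most $|\varrho((s-s')/\Delta_j)|$.

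So for large $j$, the integral $\int(Y_s-1)_+\,ds$ has mean at least $cj^{-2}$ and variance at most $Cj^{-2}\Delta_j$. By Chebyshev's inequality and the Borel--Cantelli lemma, the left side of \eqref{crit} is almost surely at least $cj^{-2}4^{-jH/(1-H)}$ for all large $j$. This eventually exceeds $4^{-j}$, because $H<1/2$. Lemma~\ref{lem:unstable} applies as soon as $T\le1$ and the oscillation of $x$ on $[0,T]$ is less than $1$.

If $\gamma<H$, then $x$ defines a rough path. Were comparison true, the proof of Theorem~\ref{thm:main}(iii) would give convergence of the $u^k$.

(ii) Let $M$ be a large integer, $s_j=M2^{-j-1}$ and $\Delta_j=8^{-j-1}$. Choose $j_0\ge2$ with $T:=s_{j_0}\le1$. Set $w_0=0$ and
\[
w_s=2^{-j}\sin\big(\pi(s-s_{j+1})/\Delta_j\big)\qquad\text{on }[s_{j+1},s_j],\quad j\ge j_0.
\]
The $j$th block contains $M4^j$ periods. Put $x_t=-w_{T-t}$ for $t\le T$, and $x_t=0$ afterwards. The integrand in \eqref{crit} is $(2w_s-2^{-j})_+$, so the integral is at least $cM4^{-j}$. For large $M$, the path $x$ is therefore unstable at time $T$.

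Let $\rho=2^{-i}$. The blocks $j\le i$ have total variation at most $CM2^i$. On the union $I'$ of the other blocks,
\[
\|\bx\|_{I'}^{1/\gamma}\le CM\sum_{j>i}4^j2^{-j/\gamma}\le CM4^i\rho^{1/\gamma}.
\]
This tends to $0$ as $i\to\infty$, so $x$ defines a rough path. By superadditivity of $\|\bx\|^{1/\gamma}$, both parts split into at most $CM4^i$ intervals of norm at most $\rho$. Hence $Q([0,T])\le CM$.

Finally, $x$ is locally Lipschitz on $[0,T)$. By Remark~\ref{rem:local}, a viscosity solution would be the limit of classical solutions $u^k$ on $[0,T)\times\bO$. Since viscosity solutions are continuous, this contradicts instability.
\end{proof}

\end{document}
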